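\documentclass[12pt,a4paper]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[WLP of Simplicial Spheres]{The Weak Lefschetz Property Fails for Simplicial Spheres in Odd Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1980, R.\ Stanley proved that in characteristic zero the face ring of a simplicial polytope has an Artinian reduction with the strong Lefschetz property. The algebraic $g$-conjecture predicts the same for every simplicial sphere over every infinite field, and it is a theorem in characteristics $0$ and $2$. We show that it is false in every other characteristic. More precisely, in each even dimension at least six, the set of characteristics in which a PL sphere fails the weak Lefschetz property can be any finite set of odd primes, and no other set occurs. Our spheres are built around skeleta of manifolds whose homology has odd torsion.
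\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be an infinite field and let $\Sigma$ be a simplicial sphere of dimension $n$. Put $d := n+1$. For a linear system of parameters $\Theta = (\theta_1,\ldots,\theta_d)$ of the face ring $\K[\Sigma]$, consider the Artinian reduction
\begin{align*}
    A := \K[\Sigma]/(\Theta),
\end{align*}
a Gorenstein algebra of socle degree $d$. We say that $\Sigma$ has the \emph{weak Lefschetz property} (WLP) over $\K$ if $\Theta$ and a linear form $\ell$ can be chosen so that every map $\times\ell : A_i \to A_{i+1}$ has maximal rank. It has the \emph{strong Lefschetz property} (SLP) if they can be chosen so that $\times \ell^{d-2i} : A_i \to A_{d-i}$ is bijective for all $i \leq d/2$. Both properties depend on $\K$ only through its characteristic. Stanley \cite{Sta80a} deduced from the hard Lefschetz theorem that boundaries of simplicial polytopes have the SLP in characteristic $0$. The \emph{algebraic $g$-conjecture} predicts the SLP for all simplicial spheres over all infinite fields.

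The simplest spheres are joins of boundaries of simplices, and a special choice of $\Theta$ turns their face rings into monomial complete intersections. These algebras have the SLP in characteristic $0$ \cite{Sta80b,Wat87}, but often fail the WLP in characteristic $p$. The failures were classified by Kyomuhangi, Marangone, Raicu, and Reed \cite{KMRR26} and described geometrically by LaClair \cite{LaC26}. They are caused by the choice of $\Theta$: Murai \cite{Mur10} proved that a class of spheres containing these joins has the SLP in every characteristic. For arbitrary simplicial spheres, following work of Adiprasito \cite{Adi18}, Papadakis and Petrotou \cite{PP20} proved the SLP in characteristic $2$, and characteristic $0$ follows by specialization \cite{KX23}. Their proof shows that $A$ is \emph{anisotropic} for generic $\Theta$, meaning that $u^2 \neq 0$ for every non-zero $u \in A_i$ with $i \leq d/2$. In characteristic $p$, Karu, Larson, and Stapledon \cite{KLS24} showed that $u^p \neq 0$ when $i \leq d/p$. A proof of the SLP in all characteristics was announced in the preprint \cite{APP21}.

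In this paper, we show that in odd characteristic there are spheres for which no choice of $\Theta$ works. This disproves the algebraic $g$-conjecture in every odd characteristic, and it contradicts the statement announced in \cite{APP21} in those characteristics. It does not affect the results in characteristics $0$ and $2$, or the numerical $g$-theorem which follows from them.

Let $\NL(\Sigma)$ denote the set of characteristics in which $\Sigma$ fails the WLP. Our main result determines which sets occur.

\begin{theoremx}
\label{thm:A}
Let $k \geq 3$, and let $P$ be a set of characteristics. There is a simplicial sphere $\Sigma$ of dimension $2k$ with
\begin{align*}
    \NL(\Sigma) = P
\end{align*}
if and only if $P$ is a finite set of odd primes. In that case $\Sigma$ can be taken to be a PL sphere.
\end{theoremx}

The construction also applies in odd dimensions and below the middle degree.

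\begin{theoremx}
\label{thm:B}
Let $n = 6$ or $n \geq 8$, and let $P$ be a finite set of odd primes. There is a PL sphere $\Sigma$ of dimension $n$ such that the following hold whenever $\operatorname{char}\K \in P$ and $\frac n3 + 1 \leq i \leq \frac n2$.
\begin{enumerate}
    \item For every $\Theta$ and every form $g$ of degree $d-2i$, the map $\times g : A_i \to A_{d-i}$ has a kernel of dimension at least $\binom{d}{i}$. In particular, $\Sigma$ fails the SLP.
    \item For generic $\Theta$, there is a non-zero $u \in A_i$ with $u^2 = 0$.
\end{enumerate}
\end{theoremx}

In characteristic $3$, the result of \cite{KLS24} excludes elements of square zero in degrees $i \leq \frac{n+1}{3}$. So the lower bound on $i$ in Theorem \ref{thm:B}(2) is then optimal up to one degree. Our methods do not decide the SLP for polytopes or for spheres of dimension $4$, $5$ or $7$, nor the WLP in odd dimensions.

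The proof exploits the fact that algebra and topology respond to different primes. Let $M$ be a closed $2k$-manifold with the homology of a sphere, except for a group $\Z/p$ in degrees $k-1$ and $k$. In characteristic $p$, Schenzel's formula \cite{Sch81} shows that an Artinian reduction of its face ring is larger in degree $k+1$ than in degree $k$. This is a property of the $k$-skeleton of $M$, and it prevents the WLP for every $2k$-sphere containing that skeleton. On the other hand, the obstruction to embedding the skeleton in $\R^{2k}$ involves only the prime $2$, at which $M$ looks like a sphere. For odd $p$ the skeleton therefore embeds, and a theorem of Adiprasito and Pat\'akov\'a \cite{AP25} completes it to a sphere. This gives the forward inclusion $P \subseteq \NL(\Sigma)$. For the reverse inclusion, we remove all other primes by stellar subdivisions. The link between Lefschetz properties and embeddability goes back to Kalai and Sarkaria (see \cite{Kal02}), and \cite{Adi18} uses it to restrict embeddable complexes. We use it in the opposite direction.

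Section 2 collects the background and proves both theorems.

\section{Results}

All simplicial complexes are finite unless stated otherwise. Triangulations of PL manifolds are assumed to be PL, so their links are PL spheres. A triangulated closed $n$-manifold $\Delta$ is a \emph{homology sphere over $\K$} if it has the $\K$-homology of $S^n$. Its Artinian reductions are then Gorenstein of socle degree $n+1$, and their Hilbert function is the $h$-vector of $\Delta$ \cite[Chapter II]{Sta96}. For a set of vertices $\sigma$, we write $x_\sigma := \prod_{v \in \sigma} x_v$. A list of forms is \emph{generic} if its coefficients are algebraically independent over the prime field. We enlarge $\K$ when such forms are needed.

\begin{rem}
\label{rem:semi}
The dimension of $[\K[\Delta]/(g_1,\ldots,g_s)]_j$ is the dimension of the cokernel of a matrix whose entries are integer polynomials in the coefficients of $g_1,\ldots,g_s$. In a fixed characteristic and for fixed degrees, it is therefore smallest for generic forms. The minimum is also attained on a non-empty Zariski open set of forms over any infinite field of that characteristic.
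\end{rem}

Fix $k \geq 1$. For a complex $\Delta$ and generic linear forms in characteristic $p \geq 0$, put
\begin{align*}
    C_p(\Delta) := [\K[\Delta]/(\theta_1,\ldots,\theta_{2k+2})]_{k+1}, \qquad \delta_p(\Delta) := \dim_\K C_p(\Delta).
\end{align*}

\begin{lemma}
\label{lem:delta}
The numbers $\delta_p$ have the following properties.
\begin{enumerate}
    \item $\delta_p(\Delta)$ depends only on the $k$-skeleton of $\Delta$, and $\delta_p(\Gamma) \leq \delta_p(\Delta)$ for every subcomplex $\Gamma \subseteq \Delta$.
    \item If $\delta_p(\Delta) = 0$ for some $p \geq 0$, then $\delta_q(\Delta) = 0$ for $q = 0$ and for all but finitely many primes $q$.
    \item A simplicial sphere $\Sigma$ of dimension $2k$ has the WLP in characteristic $p$ if and only if $\delta_p(\Sigma) = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A monomial of degree at most $k+1$ involves at most $k+1$ vertices, and $\K[\Gamma]$ is a quotient of $\K[\Delta]$. This gives (1). In (2), some maximal minor of the matrix in Remark \ref{rem:semi} is a non-zero integer polynomial, and it stays non-zero modulo almost all primes.

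For (3), we have $\dim A_k = \dim A_{k+1}$, so the WLP forces $[A/\ell A]_{k+1} = 0$ for some $\Theta$ and $\ell$. Conversely, if this space vanishes, then $\times \ell : A_i \to A_{i+1}$ is surjective for $i \geq k$. By duality it is injective for $i \leq k$. Now apply Remark \ref{rem:semi}.
\end{proof}

We next introduce the manifolds used in the construction.

\begin{lemma}
\label{lem:manifold}
Let $2 \leq i \leq n/2$ and $N \geq 2$. There is a closed connected orientable PL $n$-manifold $M = M(n,i,N)$ whose reduced integral homology in degrees less than $n$ is the direct sum of a group $\Z/N$ in degree $i$ and a group $\Z/N$ in degree $n-1-i$.
\end{lemma}

\begin{proof}
Take a cycle with vertices $a_j$, $j \in \Z/3N$, and a cycle with vertices $b_j$, $j \in \Z/3$. Their join is a $3$-sphere. In it, the triangles $\{a_j,a_{j+1},b_{j+1}\}$ and $\{a_j,b_j,b_{j+1}\}$ form the mapping cylinder of a map of circles of degree $N$. Coning off the first cycle gives a subcomplex of a PL $4$-sphere whose only reduced homology is $\Z/N$ in degree $1$. We suspend $i-1$ times. Since $i+3 \leq n+1$, we obtain a polyhedron $Z \subseteq S^{n+1}$ whose only reduced homology is $\Z/N$ in degree $i$.

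Let $W$ be a regular neighborhood of $Z$, let $W'$ be the closure of its complement, and put $M := \partial W$. Then $M$ is a closed orientable PL manifold. For $j < n$, the Mayer--Vietoris sequence and Alexander duality give
\begin{align*}
    \widetilde H_j(M;\Z) \cong \widetilde H_j(W;\Z) \oplus \widetilde H_j(W';\Z) \cong \widetilde H_j(Z;\Z) \oplus \widetilde H^{n-j}(Z;\Z),
\end{align*}
as required.
\end{proof}

We recall Schenzel's formula \cite{Sch81}; see also \cite[Theorem II.8.2]{Sta96}. Let $\Delta$ triangulate a closed manifold of dimension $d-1$, with reduced Betti numbers $\beta_l$ over $\K$. For any linear system of parameters $\Theta$ and $0 \leq j \leq d$,
\begin{equation}
\label{eq:schenzel}
    \dim_\K [\K[\Delta]/(\Theta)]_j = h_j(\Delta) + \binom{d}{j} \sum_{l=0}^{j-2} (-1)^{j-l} \beta_l.
\end{equation}

\begin{lemma}
\label{lem:HF}
Let $\Delta$ be a triangulation of $M(n,i,N)$, put $d = n+1$, and suppose that $p = \operatorname{char}\K$ is a prime dividing $N$. For any linear system of parameters $\Theta$ of $\K[\Delta]$,
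\begin{align*}
    \dim_\K [\K[\Delta]/(\Theta)]_{d-i} - \dim_\K [\K[\Delta]/(\Theta)]_{i} \geq \binom{d}{i}.
\end{align*}
\end{lemma}

\begin{proof}
For $l < n$, the group $\widetilde H_l(M;\Z)$ is finite. Let $\tau_l$ be the dimension of $\widetilde H_l(M;\Z) \otimes \F_p$. The universal coefficient theorem gives $\beta_l = \tau_l + \tau_{l-1}$, so the alternating sum in \eqref{eq:schenzel} equals $\tau_{j-2}$. Since $\Delta$ is a homology sphere over $\mathbb{Q}$, we have $h_i(\Delta) = h_{d-i}(\Delta)$. The difference in question is therefore $\binom{d}{i}(\tau_{n-1-i} - \tau_{i-2})$. Here $\tau_{n-1-i} \geq 1$, while $\tau_{i-2} = 0$ because $i - 2 < \min\{i, n-1-i\}$.
\end{proof}

\begin{ex}
Let $n = 6$ and $i = N = 3$, so that $H_2(M;\Z) = H_3(M;\Z) = \Z/3$. For any triangulation $\Delta$ of $M$, an Artinian reduction in characteristic $3$ has dimension $h_3(\Delta)$ in degree $3$ and dimension $h_3(\Delta) + 35$ in degree $4$. Both degrees depend only on the $3$-skeleton of $\Delta$. We will place this skeleton in a PL $6$-sphere. In characteristic $3$, every map $\times \ell : A_3 \to A_4$ for that sphere then has corank at least $35$.
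\end{ex}

\subsection{Forward Inclusion}

The \emph{deleted product} $\widetilde\Gamma$ of a complex $\Gamma$ is the union of the cells $\sigma \times \tau$, where $\sigma$ and $\tau$ are disjoint faces of $\Gamma$. The group $\Z/2$ acts on it by exchanging the factors, and on spheres by the antipodal map. We use the following theorem of Weber. For $n = 2r$, it is the classical embedding criterion of van Kampen, Shapiro, and Wu.

\begin{theorem}[\cite{Web67}]
\label{thm:weber}
Let $\Gamma$ be a simplicial complex of dimension $r$, and suppose that $2n \geq 3(r+1)$. If there is a $\Z/2$-equivariant map $\widetilde\Gamma \to S^{n-1}$, then $\Gamma$ has a PL embedding in $\R^n$.
\end{theorem}

\begin{prop}
\label{prop:embed}
Let $\Delta$ be a triangulation of a closed PL $n$-manifold $M$ which is a homology sphere over $\F_2$. If $r \geq 1$ and $2n \geq 3(r+1)$, then the $r$-skeleton $\Gamma$ of $\Delta$ has a PL embedding in $\R^n$.
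\end{prop}

\begin{proof}
Note that $n \geq 3$ and $r \leq n-2$. Let $U$ be the complement in $M$ of a point in the interior of a facet. Then $U$ contains $\Gamma$, it is acyclic over $\F_2$, and it has the homotopy type of a finite complex. Put
\begin{align*}
    Y := \{(x,y) \in U \times U : x \neq y\}.
\end{align*}
In a PL chart $\R^n \subseteq U$, let $S := \{(x,-x) : \|x\|_\infty = 1\} \subseteq Y$. The exchange of factors is a free PL involution of $Y$ preserving $S$. We choose an invariant (infinite) triangulation of $Y$ in which $S$ is a subcomplex, and write $Y^{(j)}$ for its $j$-skeleton. We will show that
\begin{enumerate}
    \item the groups $H_j(Y,S;\Z)$ are finite of odd order,
    \item so are the equivariant cohomology groups $H^j_{\Z/2}(Y,S;\pi)$, for every finitely generated $\Z/2$-module $\pi$,
    \item there is an equivariant map $Y^{(2r)} \cup S \to S^{n-1}$.
\end{enumerate}
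The complex $\widetilde\Gamma \subseteq Y$ has dimension at most $2r$, so cellular approximation gives an equivariant map $\widetilde\Gamma \to Y^{(2r)}$. The proposition then follows from (3) and Theorem \ref{thm:weber}.

\textbf{Claim 1}. The groups $H_j(Y,S;\Z)$ are finite of odd order.

\textit{Proof of Claim 1.} The first projection $Y \to U$ is a fiber bundle, with fiber $U \setminus \{0\}$ over the origin of the chart. The fiber has finitely generated homology. The exact sequence of the pair $(U, U \setminus\{0\})$ shows that a small sphere around $0$ maps isomorphically to the fiber on $\F_2$-homology. In particular, each $\F_2$-homology group of the fiber has order at most $2$, so the monodromy acts trivially on it. By the Serre spectral sequence, $Y$ has finitely generated integral homology, and the inclusion of the fiber is an isomorphism on $\F_2$-homology. The homotopy $(tx,-x)$, $0 \leq t \leq 1$, moves $S$ to a small sphere in the fiber. Hence $H_j(Y,S;\Z)$ is finitely generated and $H_j(Y,S;\F_2) = 0$ for all $j$, which proves the claim.

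\textbf{Claim 2}. The groups $H^j_{\Z/2}(Y,S;\pi)$ are finite of odd order.

\textit{Proof of Claim 2.} By Claim 1 and the universal coefficient theorem, each $H^t(Y,S;\pi)$ is finite of odd order. So is each term $H^s(\Z/2;H^t(Y,S;\pi))$ of the Cartan--Leray spectral sequence, which converges to $H^{s+t}_{\Z/2}(Y,S;\pi)$.

\textbf{Claim 3}. There is an equivariant map $Y^{(2r)} \cup S \to S^{n-1}$.

\textit{Proof of Claim 3.} We use equivariant obstruction theory \cite[Section II.3]{tD87}. The equivariant map $S \to S^{n-1}$ sending $(x,-x)$ to $x/\|x\|_2$ extends equivariantly over $Y^{(n-1)}$, because $S^{n-1}$ is $(n-2)$-connected. Suppose that $f : Y^{(j)} \cup S \to S^{n-1}$ is equivariant, where $n-1 \leq j \leq 2r-1$. It has an obstruction class
\begin{align*}
    o(f) \in H^{j+1}_{\Z/2}(Y,S;\pi_j(S^{n-1})).
\end{align*}
If this class vanishes, then the restriction of $f$ to $Y^{(j-1)} \cup S$ extends equivariantly over $Y^{(j+1)} \cup S$. By Claim 2, we have $e \cdot o(f) = 0$ for some odd positive integer $e$.

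Let $g$ be the self-map of $S^{n-1} = S^1 * S^{n-3}$ given by $z \mapsto z^e$ on $S^1$ and the identity on $S^{n-3}$. It has degree $e$, and it is equivariant because $e$ is odd. Since $j \leq 2r - 1 \leq 2n-5$, Freudenthal's theorem shows that every element of $\pi_j(S^{n-1})$ is a suspension. Hence $g$ acts on $\pi_j(S^{n-1})$ as multiplication by $e$, and
\begin{align*}
    o(g \circ f) = e \cdot o(f) = 0.
\end{align*}
We obtain an equivariant map on $Y^{(j+1)} \cup S$, and the claim follows by induction on $j$.
\end{proof}

A PL embedding realizes a subdivision of $\Gamma$ inside a triangulated sphere, but we need $\Gamma$ itself. The next lemma is a case of the theorem of Adiprasito and Pat\'akov\'a \cite{AP25}. We include a proof, which rests on two standard results.

First, PL homeomorphic complexes are related by a finite sequence of stellar subdivisions and their inverses (Alexander and Newman; see \cite[Theorem 4.5]{Lic99}). Second, suppose that an edge $\{a,w\}$ of a PL sphere satisfies the \emph{link condition} $\lk(a) \cap \lk(w) = \lk(\{a,w\})$. Then identifying $w$ with $a$ produces a PL sphere of the same dimension \cite[Theorem 1.4]{Nev07}.

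\begin{lemma}[\cite{AP25}]
\label{lem:extend}
A simplicial complex with a PL embedding in $\R^n$ is isomorphic to a subcomplex of a PL sphere of dimension $n$.
\end{lemma}

\begin{proof}
Call a complex \emph{admissible} if it satisfies the conclusion. Some subdivision of the given complex is admissible, and stellar subdivisions preserve admissibility. It is therefore enough to show that a complex $X$ is admissible whenever its stellar subdivision $X'$ at a face $\gamma$ is a subcomplex of a PL $n$-sphere $\Sigma$. We may assume that $|\gamma| \geq 2$. Let $w$ be the new vertex, and choose $a \in \gamma$.

The edge $\{a,w\}$ satisfies the link condition in $X'$. Indeed, let $\sigma$ lie in the links of both $a$ and $w$. Then $\sigma = \alpha \cup \tau$ with $\alpha \subsetneq \gamma$ and $\tau \in \lk_X(\gamma)$. No face of $X'$ contains $\gamma$, so $\alpha \cup \{a\} \neq \gamma$. Hence $\sigma \cup \{a,w\} \in X'$.

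Let $\Sigma'$ be the barycentric subdivision of $\Sigma$ relative to $X'$. Its faces are the sets $\sigma \cup \{b_{\tau_1},\ldots,b_{\tau_s}\}$ with $\sigma \in X'$ and $s \geq 0$, where $\sigma \subseteq \tau_1 \subsetneq \cdots \subsetneq \tau_s$, the $\tau_j$ are faces of $\Sigma$ outside $X'$, and $b_\tau$ is the barycenter of $\tau$. From this description, $\{a,w\}$ also satisfies the link condition in $\Sigma'$. Identifying $w$ with $a$ turns $\Sigma'$ into a PL $n$-sphere, and it turns the subcomplex $X'$ into $X$.
\end{proof}

We can now construct the spheres.

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume that $P$ is non-empty. Let $N$ be the product of the primes in $P$. For each integer $i$ with $\frac n3 + 1 \leq i \leq \frac n2$, choose a triangulation $\Delta_i$ of $M(n,i,N)$, and let $\Gamma_i$ be its $(n-i)$-skeleton. Such integers $i$ exist because $n = 6$ or $n \geq 8$.

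Since $N$ is odd, $\Delta_i$ is a homology sphere over $\F_2$. The lower bound on $i$ says that $2n \geq 3(n-i+1)$. By Proposition \ref{prop:embed}, each $\Gamma_i$ has a PL embedding in $\R^n$, and so does their disjoint union. Lemma \ref{lem:extend} gives a PL $n$-sphere $\Sigma$ containing every $\Gamma_i$ as a subcomplex.

Fix $i$, and suppose that $\operatorname{char}\K \in P$. The rings $\K[\Gamma_i]$ and $\K[\Delta_i]$ agree in degrees at most $n-i+1 = d-i$. Generic $\Theta$ restricts to a linear system of parameters of $\K[\Delta_i]$. For such $\Theta$, Lemma \ref{lem:HF} shows that the quotient $\bar A := \K[\Gamma_i]/(\Theta)$ of $A$ satisfies
\begin{equation}
\label{eq:jump}
    \dim_\K \bar A_{d-i} - \dim_\K \bar A_i \geq \binom{d}{i}.
\end{equation}
Hence $\dim_\K [A/gA]_{d-i} \geq \binom di$ when $\Theta$ and $g$ are generic. By Remark \ref{rem:semi}, the same holds for all $\Theta$ and $g$. Since $\dim_\K A_i = \dim_\K A_{d-i}$, this proves (1).

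For (2), let $J$ be the kernel of $A \to \bar A$. By \eqref{eq:jump}, we have $\dim_\K J_i > \dim_\K J_{d-i}$. As $A_d$ is one-dimensional, there is a non-zero $u \in J_i$ with $uJ_{d-i} = 0$. Now $uA_{d-2i} \subseteq J_{d-i}$, so $u^2 A_{d-2i} = 0$. Since $A$ is Gorenstein, $u^2 = 0$.
\end{proof}

For $n = 2k$ and $i = k$, this sphere satisfies $P \subseteq \NL(\Sigma)$, which is the forward inclusion in Theorem \ref{thm:A}.

\subsection{Reverse Inclusion}

It remains to remove the unwanted characteristics. The next lemma shows that subdividing a $k$-face never increases $\delta_p$, and gives a condition under which $\delta_p$ drops. See \cite{BN10} for earlier results on Lefschetz properties under stellar subdivisions.

\begin{lemma}
\label{lem:stellar}
Let $\Delta$ be a triangulation of a closed PL $2k$-manifold which is a homology sphere in characteristic $p \geq 0$. Let $\Delta'$ be its stellar subdivision at a face $\gamma$ of dimension $k$. Then $\delta_p(\Delta') \leq \delta_p(\Delta)$, and the inequality is strict if $x_\gamma \neq 0$ in $C_p(\Delta)$.
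\end{lemma}

\begin{proof}
Let $w$ be the new vertex and let $T := \lk_\Delta(\gamma)$, a sphere of dimension $k-1$. Let $B$ be the closed star of $\gamma$ in $\Delta$, let $D$ be the cone over $B$ with apex $w$, and put $\Delta^+ := \Delta \cup D$. The complex $\Delta'$ consists of the faces of $\Delta^+$ which do not contain $\gamma$. Hence
\begin{equation}
\label{eq:prime}
    C_p(\Delta') = C_p(\Delta^+)/\K x_\gamma.
\end{equation}
Put $m := 2k+2$, and let $\Theta = (\theta_1,\ldots,\theta_m)$ be generic linear forms on $\Delta^+$. Write $\theta_s = \bar\theta_s + a_s x_w$, where $\bar\theta_s$ does not involve $x_w$.

The ring $\K[D] = \K[T][x_v : v \in \gamma \cup \{w\}]$ is Cohen--Macaulay of dimension $m$, so $\Theta$ is a regular sequence on it. Put $R := \K[D]/(\Theta)$. After row reduction, $\Theta$ restricted to $D$ consists of forms $x_v - \lambda_v$ for $v \in \gamma \cup \{w\}$, and forms $\eta_1,\ldots,\eta_k$, where the $\lambda_v$ and $\eta_j$ together are generic linear forms on $T$. Thus $R \cong \K[T]/(\eta_1,\ldots,\eta_k)$, and $R_k$ is one-dimensional. A product of $k$ generic linear forms is non-zero in $R_k$, so
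\begin{equation}
\label{eq:nonzero}
    x_{\gamma \setminus \{v\}} \neq 0 \text{ in } R_k \qquad \text{for every } v \in \gamma.
\end{equation}

The kernel of $\K[\Delta^+] \to \K[\Delta]$ is $x_w\K[\Delta^+] \cong \K[D](-1)$. This gives an exact sequence
\begin{equation}
\label{eq:exact}
    R_k \xrightarrow{\ x_w\ } C_p(\Delta^+) \longrightarrow C_p(\Delta) \longrightarrow 0.
\end{equation}
Since $\Delta$ is an induced subcomplex of $\Delta^+$, we may regard $\K[\Delta]$ as a subring of $\K[\Delta^+]$. For $g_1,\ldots,g_m \in \K[\Delta]_k$, we then have
\begin{equation}
\label{eq:G}
    \sum_s \theta_s g_s = \sum_s \bar\theta_s g_s + x_w G, \qquad \text{where } G := \sum_s a_s g_s.
\end{equation}

\underline{Case 1.} Suppose that $x_\gamma \neq 0$ in $C_p(\Delta)$. Put $A := \K[\Delta]/(\bar\theta_1,\ldots,\bar\theta_{m-1})$ and $\ell := \bar\theta_m$, so that $x_\gamma \notin \ell A_k$. Under the perfect pairing $A_k \times A_{k+1} \to A_{2k+1}$, the space $\ell A_k$ is the orthogonal complement of the kernel of $\ell$ on $A_k$. Hence there is $u \in A_k$ with $\ell u = 0$ and $ux_\gamma \neq 0$. Choose $g_1,\ldots,g_m \in \K[\Delta]_k$ with $\sum_s \bar\theta_s g_s = 0$ such that $g_m$ represents $u$. By \eqref{eq:G}, we have $x_wG = 0$ in $C_p(\Delta^+)$.

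We show that $G \neq 0$ in $R_k$. Otherwise $G = \sum_s \theta_s f_s$ in $\K[D]$ for some forms $f_s$, and \eqref{eq:G} gives
\begin{align*}
    \sum_s \theta_s(g_s - x_wf_s) = 0 \qquad \text{in } \K[D].
\end{align*}
As $\Theta$ is a regular sequence, $g_m - x_wf_m \in (\theta_1,\ldots,\theta_{m-1})$. Setting $x_w = 0$, we find that $g_m \in (\bar\theta_1,\ldots,\bar\theta_{m-1})$ in $\K[B]$. But $x_\gamma$ annihilates the kernel of $\K[\Delta] \to \K[B]$, so $ux_\gamma = 0$, a contradiction.

Thus the first map in \eqref{eq:exact} is zero, and $C_p(\Delta^+) \cong C_p(\Delta)$. By \eqref{eq:prime}, we get $\delta_p(\Delta') = \delta_p(\Delta) - 1$.

\underline{Case 2.} Suppose that $x_\gamma = \sum_s \bar\theta_s g_s$ in $\K[\Delta]$, with $g_s \in \K[\Delta]_k$. By \eqref{eq:G}, we have $x_\gamma = -x_wG$ in $C_p(\Delta^+)$. If $G \neq 0$ in $R_k$, then $x_\gamma$ spans the image of $R_k$ in \eqref{eq:exact}. In that case \eqref{eq:prime} gives $\delta_p(\Delta') = \delta_p(\Delta)$.

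Suppose instead that $G = 0$ in $R_k$. Fix $v \in \gamma$, and let $b_s$ be the coefficient of $x_v$ in $\theta_s$. The forms $\theta'_s := \bar\theta_s + (a_s + b_s)x_w$ are again generic, and they have the same restriction to $\Delta$. Put $G' := \sum_s (a_s+b_s)g_s$. It suffices to show that $G' \notin (\Theta')$ in $\K[D]$, since the previous paragraph then applies with $\Theta'$ in place of $\Theta$.

Let $\varphi$ be the automorphism of $\K[D]$ which sends $x_v$ to $x_v + x_w$ and fixes the other variables. Then $\varphi(\theta_s) = \theta'_s$. In $\K[D]$, we have
\begin{align*}
    x_\gamma + x_wG = \sum_s \theta_s g_s \qquad \text{and} \qquad x_\gamma + x_wG' = \sum_s \theta'_s g_s.
\end{align*}
Applying $\varphi$ to the first equation and subtracting the second, we obtain
\begin{align*}
    x_w\left(x_{\gamma \setminus \{v\}} + \varphi(G) - G'\right) = \sum_s \theta'_s\left(\varphi(g_s) - g_s\right).
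\end{align*}
Each $\varphi(g_s) - g_s$ is divisible by the non-zerodivisor $x_w$, which we cancel. Since $G \in (\Theta)$, we have $\varphi(G) \in (\Theta')$. It follows that $G' \equiv x_{\gamma \setminus \{v\}}$ modulo $(\Theta')$, and this class is non-zero by \eqref{eq:nonzero} applied to $\Theta'$.
\end{proof}

Repeating such subdivisions handles all the characteristics we need at once.

\begin{prop}
\label{prop:remove}
Let $\Delta$ be a triangulation of a closed PL $2k$-manifold, and let $\Gamma \subseteq \Delta$ be a subcomplex. Let $Q$ be a set of characteristics containing $0$. Suppose that for every $q \in Q$, the complex $\Delta$ is a homology sphere in characteristic $q$ and $\delta_q(\Gamma) = 0$. Then some iterated stellar subdivision $\Delta^*$ of $\Delta$ contains $\Gamma$ as a subcomplex and satisfies $\delta_q(\Delta^*) = 0$ for all $q \in Q$.
\end{prop}

\begin{proof}
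Suppose that $\delta_q(\Delta) > 0$ for some $q \in Q$. Since $C_q(\Gamma) = 0$, the space $C_q(\Delta)$ is spanned by monomials whose support is not a face of $\Gamma$. Among those which are non-zero in $C_q(\Delta)$, choose a monomial $\mu$ whose support $\gamma$ is as large as possible.

We claim that $\mu$ is squarefree. Suppose that $x_v^2$ divides $\mu$. The forms $\theta_s$ are generic and $|\gamma| \leq 2k+2$, so some linear combination of them equals $x_v - \sum_{y \notin \gamma} c_y x_y$ with $c_y \in \K$. Substituting for one factor $x_v$, we express $\mu$ in $C_q(\Delta)$ through monomials whose supports strictly contain $\gamma$. This contradicts the choice of $\mu$.

Thus $\gamma$ is a $k$-face outside $\Gamma$ with $x_\gamma \neq 0$ in $C_q(\Delta)$. The stellar subdivision at $\gamma$ still contains $\Gamma$. By Lemma \ref{lem:stellar}, it decreases $\delta_q$ and does not increase $\delta_{q'}$ for any $q' \in Q$.

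We first repeat this step with $q = 0$ until $\delta_0$ vanishes. By Lemma \ref{lem:delta}(2), the sum $\sum_{q \in Q} \delta_q$ is then finite. Each further step decreases this sum, so the process terminates.
\end{proof}

We now have everything needed for the main result.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\Sigma$ be a simplicial sphere of dimension $2k$. It has the WLP in characteristic $2$ by \cite{PP20} (see also \cite{KX23}). By Lemma \ref{lem:delta}(2) and (3), the set $\NL(\Sigma)$ is finite and does not contain $0$. So it is a finite set of odd primes.

Conversely, let $P$ be a finite set of odd primes. If $P$ is empty, take the boundary of a $(2k+1)$-simplex, whose Artinian reductions are isomorphic to $\K[x]/(x^{2k+2})$. Otherwise, let $N$ be the product of the primes in $P$, and let $Q$ be the set of characteristics outside $P$.

The manifold $M = M(2k,k,N)$ is a homology sphere in every characteristic in $Q$. Proposition \ref{prop:remove}, applied with the subcomplex $\{\emptyset\}$, gives a triangulation $\Delta$ of $M$ with $\delta_q(\Delta) = 0$ for all $q \in Q$. Let $\Gamma$ be its $k$-skeleton. By Lemmas \ref{lem:delta}(1) and \ref{lem:HF},
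\begin{align*}
    \delta_q(\Gamma) = 0 \ \text{ for } q \in Q, \qquad \delta_p(\Gamma) \geq \binom{2k+1}{k} \ \text{ for } p \in P.
\end{align*}

Since $N$ is odd and $4k \geq 3(k+1)$, Proposition \ref{prop:embed} and Lemma \ref{lem:extend} give a PL $2k$-sphere containing $\Gamma$. We apply Proposition \ref{prop:remove} to this sphere and its subcomplex $\Gamma$. The result is a PL sphere $\Sigma \supseteq \Gamma$ with $\delta_q(\Sigma) = 0$ for all $q \in Q$. For $p \in P$, we have $\delta_p(\Sigma) \geq \delta_p(\Gamma) > 0$. Lemma \ref{lem:delta}(3) now shows that $\NL(\Sigma) = P$.
\end{proof}

\begin{thebibliography}{KMRR26}

\bibitem[Adi18]{Adi18}
K.~Adiprasito.
\newblock Combinatorial Lefschetz theorems beyond positivity.
\newblock arXiv:1812.10454, 2018.

\bibitem[AP25]{AP25}
K.~Adiprasito and Z.~Pat\'akov\'a.
\newblock A higher-dimensional version of F\'ary's theorem.
\newblock {\em Bull. Lond. Math. Soc.}, 57, 2025.

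\bibitem[APP21]{APP21}
K.~Adiprasito, S.~A. Papadakis, and V.~Petrotou.
\newblock Anisotropy, biased pairings, and the Lefschetz property for pseudomanifolds and cycles.
\newblock arXiv:2101.07245, 2021.

\bibitem[BN10]{BN10}
E.~Babson and E.~Nevo.
\newblock Lefschetz properties and basic constructions on simplicial spheres.
\newblock {\em J. Algebraic Combin.}, 31:111--129, 2010.

\bibitem[Kal02]{Kal02}
G.~Kalai.
\newblock Algebraic shifting.
\newblock In {\em Computational commutative algebra and combinatorics}, Adv. Stud. Pure Math. 33, pages 121--163, 2002.

\bibitem[KLS24]{KLS24}
K.~Karu, M.~Larson, and A.~Stapledon.
\newblock Differential operators, anisotropy, and simplicial spheres.
\newblock Preprint, 2024.

\bibitem[KMRR26]{KMRR26}
A.~Kyomuhangi, E.~Marangone, C.~Raicu, and E.~Reed.
\newblock Lefschetz properties for monomial complete intersections.
\newblock arXiv:2609.09534, 2026.

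\bibitem[KX23]{KX23}
K.~Karu and E.~Xiao.
\newblock On the anisotropy theorem of Papadakis and Petrotou.
\newblock {\em Algebr. Comb.}, 6:1313--1330, 2023.

\bibitem[LaC26]{LaC26}
A.~LaClair.
\newblock The non-Lefschetz locus of monomial complete intersections in positive characteristic.
\newblock arXiv:2609.26738, 2026.

\bibitem[Lic99]{Lic99}
W.~B.~R. Lickorish.
\newblock Simplicial moves on complexes and manifolds.
\newblock {\em Geom. Topol. Monogr.}, 2:299--320, 1999.

\bibitem[Mur10]{Mur10}
S.~Murai.
\newblock Algebraic shifting of strongly edge decomposable spheres.
\newblock {\em J. Combin. Theory Ser. A}, 117:1--16, 2010.

\bibitem[Nev07]{Nev07}
E.~Nevo.
\newblock Higher minors and Van Kampen's obstruction.
\newblock {\em Math. Scand.}, 101:161--176, 2007.

\bibitem[PP20]{PP20}
S.~A. Papadakis and V.~Petrotou.
\newblock The characteristic 2 anisotropicity of simplicial spheres.
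\newblock arXiv:2012.09815, 2020.

\bibitem[Sch81]{Sch81}
P.~Schenzel.
\newblock On the number of faces of simplicial complexes and the purity of Frobenius.
\newblock {\em Math. Z.}, 178:125--142, 1981.

\bibitem[Sta80a]{Sta80a}
R.~P. Stanley.
\newblock The number of faces of a simplicial convex polytope.
\newblock {\em Adv. Math.}, 35:236--238, 1980.

\bibitem[Sta80b]{Sta80b}
R.~P. Stanley.
\newblock Weyl groups, the hard Lefschetz theorem, and the Sperner property.
\newblock {\em SIAM J. Algebraic Discrete Methods}, 1:168--184, 1980.

\bibitem[Sta96]{Sta96}
R.~P. Stanley.
\newblock {\em Combinatorics and commutative algebra}.
\newblock Birkh\"auser, second edition, 1996.

\bibitem[tD87]{tD87}
T.~tom Dieck.
\newblock {\em Transformation groups}.
\newblock de Gruyter, 1987.

\bibitem[Wat87]{Wat87}
J.~Watanabe.
\newblock The Dilworth number of Artinian rings and finite posets with rank function.
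\newblock In {\em Commutative algebra and combinatorics}, Adv. Stud. Pure Math. 11, pages 303--312, 1987.

\bibitem[Web67]{Web67}
C.~Weber.
\newblock Plongements de poly\`edres dans le domaine m\'etastable.
\newblock {\em Comment. Math. Helv.}, 42:1--27, 1967.

\end{thebibliography}

\end{document}
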